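\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Bf}{\mathfrak B}
\newcommand{\mf}{\mathfrak m}
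\newcommand{\Ld}{\operatorname{L}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Exact normal forms for quantum waves]{Exact normal forms via Floquet-Bloch theory:\\ perpetual stability for quantum waves\\ in quasiperiodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $-\triangle+\lambda V$ on $\R^d$, $d\ge2$, with a Gevrey quasiperiodic potential. For almost every winding matrix and all small $\lambda$, we construct a complete family of Bloch waves, which conjugates the operator to a Fourier multiplier. The whole spectrum is purely absolutely continuous, every nonzero state propagates ballistically, and the Schr\"odinger flow stays within $O(|\lambda|^{1/2})$ of a unitary correction of the free flow for all times. The exponent $\frac12$ is optimal. For an arbitrary Diophantine winding matrix we obtain the same rate on a stretched exponential timescale.
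\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{General overview}
Let $\Lc_\lambda:=\Lc_0+\lambda V$ act on $\Ld^2(\R^d)$, with $\Lc_0:=-\triangle$ and $V$ quasiperiodic, and let
\[u_\lambda^t:=e^{-it\Lc_\lambda}u^\circ\]
be the associated flow. We ask in what sense, and for how long, this flow resembles the free one when $|\lambda|\ll1$.

\smallskip
For periodic $V$, Bloch waves diagonalize $\Lc_\lambda$ and transport is ballistic~\cite{AK}. For small analytic quasiperiodic potentials with Diophantine frequencies in dimension $d=1$, the spectrum is purely absolutely continuous~\cite{E} and transport is again ballistic~\cite{Z}. In higher dimensions the known results concern part of the spectrum. After the two-dimensional works~\cite{KS,KLSS}, Karpeshina, Parnovski, and Shterenberg~\cite{KPS,KPS2} proved, for trigonometric polynomials and almost all frequencies, that an absolutely continuous and ballistic component exists at high energies. They do not exclude other spectral components. Shi~\cite{Shi} ruled out eigenvalues in a bounded energy window at small coupling, and conjectured that the spectrum there is purely absolutely continuous.

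\smallskip
Duerinckx, Gloria, and Shirley~\cite{DGS} studied the flow directly, by putting $\Lc_\lambda$ in approximate normal form. For Gevrey potentials and Diophantine frequencies, their main theorem approximates $u^t_\lambda$ by a Fourier multiplier applied to $u^\circ$. The error is $O(\lambda^\gamma)$ for any $\gamma<\frac1{2d+1}$, and the result holds for $t\le\exp(\lambda^{-1/s})$ with some $s>0$. They left open whether an exact normal form with a bijective transform exists generically, or whether some analogue of Arnol'd diffusion takes over at later times.

\smallskip
We show that the exact normal form exists for almost all frequencies, in every dimension $d\ge2$. This removes the restriction on time and determines the spectral type at all energies. We also identify the optimal error, which is $|\lambda|^{1/2}$. One natural statement remains out of reach: we do not prove stability for all times for \emph{every} Diophantine frequency. Under that hypothesis alone, we obtain the optimal error on a stretched exponential timescale.

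\smallskip
The results are stated in Section~\ref{sec:res}, and the method is outlined in Section~\ref{sec:method}. The proofs occupy Sections~\ref{sec:sa}--\ref{sec:stab}.

\subsubsection*{Notation}
\begin{enumerate}[$\bullet$]
\item We write $\lesssim$ for $\le C\times$. Multiplicative constants, and the meaning of ``large'', may depend on the potential and its frequencies, but not on $\lambda$.
\item We set $\hat u(k):=\int e^{-ik\cdot x}u(x)\,dx$, $d^*k:=(2\pi)^{-d}dk$, and $\langle x\rangle:=1+|x|$. Unlabelled norms are $\Ld^2$ or $\ell^2$ norms. Scalar products are linear in the second argument.
\item On $\Z^M$ we let $|\xi|$ be the sup-norm, $\Lambda_L:=\{\xi:|\xi|\le L\}$, and $\|\phi\|_*:=\sup_\xi\langle\xi\rangle^{-M}|\phi(\xi)|$. The indicator of the origin is $\one_0$.
\end{enumerate}

\subsection{Quantum waves in a quasiperiodic potential}\label{sec:res}
We use the following two hypotheses, which together form the setting of~\cite{DGS}.
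\begin{enumerate}[\quad(QP)]
\item[(QP)] \emph{Gevrey quasiperiodic potential:} For a winding matrix $F\in\R^{d\times M}$ and a real function $\tilde V$ on $\T^M$,
\[V(x)=\tilde V(F^Tx)=\sum_{\xi\in\Z^M}\hat V(\xi)\,e^{iF\xi\cdot x},\qquad|\hat V(\xi)|\lesssim e^{-|\xi|^\alpha},\qquad0<\alpha\le1.\]
\item[(D)] \emph{Diophantine condition:} For some $r_0>0$, we have $|F\xi|\gtrsim|\xi|^{-r_0}$ for all $\xi\ne0$.
\end{enumerate}
To a measurable symbol $\kappa_\lambda:\R^d\to\R$ we associate $\Kc_\lambda:=\kappa_\lambda(-i\nabla)$ and the effective flow
\begin{equation}\label{eq:U}
U_\lambda^t(x):=\int_{\R^d}e^{ik\cdot x}e^{-it(|k|^2+\kappa_\lambda(k))}\,\hat u^\circ(k)\,d^*k.
\end{equation}

\begin{theor}[Exact normal form and perpetual stability]\label{th:main}
Let $M>d\ge2$ and let $\tilde V$ be as in~\emph{(QP)}. For almost every $F\in\R^{d\times M}$ there is $\lambda_0>0$ such that the following holds for all $|\lambda|\le\lambda_0$. There are a symbol $\kappa_\lambda$ and a measurable family $(\Psi_{k,\lambda})_k$ of Gevrey functions on $\T^M$ such that, for almost every $k$, the Bloch wave $e^{ik\cdot x}\Psi_{k,\lambda}(F^Tx)$ is a generalized eigenfunction of $\Lc_\lambda$ with energy $|k|^2+\kappa_\lambda(k)$. Moreover:
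\begin{enumerate}[(i)]
\item The transform $\Tc_\lambda u(x):=\int e^{ik\cdot x}\Psi_{k,\lambda}(F^Tx)\,\hat u(k)\,d^*k$ extends from a dense subspace to a unitary operator on $\Ld^2(\R^d)$, and
\[\Lc_\lambda=\Tc_\lambda(\Lc_0+\Kc_\lambda)\Tc_\lambda^{-1}.\]
\item The spectrum of $\Lc_\lambda$ is purely absolutely continuous.
\item For some $q=q(d,M,\alpha)$ and all initial data,
\begin{equation}\label{eq:main}
\sup_{t\in\R}\|u_\lambda^t-U_\lambda^t\|_{\Ld^2}\,\lesssim\,|\lambda|^{\frac12}\,\|\langle\cdot\rangle^q\hat u^\circ\|_{\Ld^\infty}.
\end{equation}
\end{enumerate}
\end{theor}

As a consequence, every state has a nonvanishing asymptotic velocity. We write $M_m^t(u_\lambda):=\|(|\cdot|/t)^mu^t_\lambda\|_{\Ld^2}$ for the rescaled moments.

\begin{cor}[Ballistic transport for all initial data]\label{cor:ball}
In the setting of Theorem~\ref{th:main}, there is a measurable map $v_\lambda:\R^d\to\R^d$, nonzero almost everywhere, with the following property. For all $u^\circ\in\Ld^2(\R^d)$ and all bounded continuous $f$, with $g:=\Tc_\lambda^{-1}u^\circ$,
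\[\lim_{t\uparrow\infty}\int_{\R^d}f(\tfrac xt)\,|u_\lambda^t(x)|^2dx=\int_{\R^d}f(v_\lambda(k))\,|\hat g(k)|^2d^*k.\]
If $u^\circ\ne0$ is a Schwartz function, then $M_m^t(u_\lambda)$ has a finite positive limit for each $m\ge1$.
\end{cor}

The next result improves the rate in~\cite[Theorem~1]{DGS} under the same hypotheses. It also shows that the rate in~\eqref{eq:main} is the best possible.

\begin{theor}[Optimal rate for all Diophantine frequencies]\label{th:dioph}
Let $d\ge1$ and assume \emph{(QP)} and~\emph{(D)}. There are $\theta,q>0$, depending only on $d,M,\alpha,r_0$, such that for $0<|\lambda|\ll1$:
\begin{enumerate}[(i)]
\item For a suitable symbol $\kappa_\lambda$, the bound~\eqref{eq:main} holds with the supremum restricted to $|t|\le\exp(|\lambda|^{-\theta})$.
\item If $V$ is not constant, there are a time $t\lesssim|\lambda|^{-1}$ and data $u^\circ$, with $|\hat u^\circ|\le1$ and $\hat u^\circ$ supported in a ball independent of $\lambda$, such that $\|u^t_\lambda-U^t_\lambda\|_{\Ld^2}\gtrsim|\lambda|^{1/2}$ for every choice of symbol.
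\end{enumerate}
\end{theor}

\begin{rems}\mbox{}
\begin{enumerate}[$\bullet$]
\item \emph{Exceptional frequencies:} As in~\cite{KPS}, the null set of matrices $F$ is implicit and depends on $\tilde V$. It does not depend on $\lambda$.
\item \emph{The symbol:} In Theorem~\ref{th:main}, $|k|^2+\kappa_\lambda(k)$ is an exact Bloch eigenvalue, whereas \cite{DGS} uses a truncated perturbation series. At resonant momenta, the labelling of Bloch waves by $k$ involves a choice.
\item \emph{Other regimes:} We treat neither large coupling at high energies nor classical waves.
\end{enumerate}
\end{rems}

\section{General method and relation to the literature}\label{sec:method}

\subsection{General method: exact normal forms}
A constant can be absorbed in $\kappa_\lambda$, so we assume $\hat V(0)=0$. We also take $0<|\lambda|\le1$, and we mostly drop $\lambda$ from the notation. The fibered operators on $\ell^2(\Z^M)$ are
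\[(H(k)\phi)(\xi):=|k+F\xi|^2\phi(\xi)+\lambda(W\phi)(\xi),\qquad(W\phi)(\xi):=\sum_\eta\hat V(\xi-\eta)\phi(\eta).\]
They are covariant: the shift $\phi\mapsto\phi(\cdot+\eta)$ conjugates $H(k)$ to $H(k+F\eta)$. For a field of sequences $a=(a_k)_k$, set $\Sc[a](x):=\sum_\xi\int e^{i(k+F\xi)\cdot x}a_k(\xi)\,d^*k$. Then
\begin{equation}\label{eq:S}
\|\Sc[a]\|\le\sum_\xi\|a_\cdot(\xi)\|_{\Ld^2(d^*k)},\qquad\Lc_\lambda\Sc[a]=\Sc[k\mapsto H(k)a_k].
\end{equation}
The identity holds when $a$ is compactly supported in $k$ and decays rapidly in $\xi$. The proof of Theorem~\ref{th:main} has five steps.

\begin{enumerate}[(S1)]
\item \emph{Isolation of resonances.} For almost every $F$, each lattice site is surrounded by a wide annulus free of resonances. This holds at all energies and all large scales.
\item \emph{Estimates along lines.} With Cartan's lemma, we deduce that resonant momenta occupy a very small part of \emph{every} line of $\R^d$.
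\item \emph{Localization.} Double resonances are rare, simultaneously for all small $\lambda$. Hence $H(k)$ has a basis of decaying eigenvectors for almost every $k$.
\item \emph{Normal form.} These eigenvectors assemble into a unitary transform. By (S2) their group velocities do not vanish, which gives absolute continuity and transport.
\item \emph{Stability.} For most $k$, one eigenvector is close to $\one_0$. The discrepancy is dominated by slabs of width $|\lambda|$ around single diffraction hyperplanes.
\end{enumerate}

\subsection{Comparison to the literature}
Steps (S1)--(S3) follow the general scheme of Bourgain, Goldstein, and Schlag~\cite{BG,BGS,B07} for lattice operators; see also~\cite{JLS}. Lemmas~\ref{lem:steep} and~\ref{lem:multi} are variants of Bourgain's elimination lemmas, and Lemma~\ref{lem:cartan} is a variant of the matrix Cartan estimate. We prove them in the form we need. This scheme was brought to the continuum in~\cite{Shi}, for bounded energies and block-diagonal $F$, and in~\cite{KPS}, for non-resonant high momenta. The idea that high-energy resonances cluster in sublattices of low rank comes from the periodic theory and from~\cite{KPS}. For the passage from dual localization to absolute continuity and transport, see~\cite{GJLS,BK,Kach}.

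The main additions here are the following. The induction is uniform in the energy, thanks to Lemma~\ref{lem:annulus}. A pigeonhole argument eliminates double resonances for all couplings at once (Lemma~\ref{lem:double}). An entropy argument shows that group velocities do not vanish, without using any spectral gap (Lemma~\ref{lem:vel}). Finally, completeness is proved for the given potential, and not just for almost every translate of $\tilde V$.

\section{Elimination of frequencies}\label{sec:sa}

\subsection{Semi-algebraic sets}
A subset of $\R^n$ has \emph{complexity $\le B$}, with $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. A map has the complexity of its graph. A set is \emph{$\rho$-thin} if it contains no open ball of radius $\rho$. In this section, $C$ depends only on the numbers of variables, and $Q$ is a unit cube of $\R^{d\times M}$. We use three standard facts.
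\begin{enumerate}[(F1)]
\item A set defined by a fixed first-order formula from sets of complexity $\le B$ has complexity $\le B^C$~\cite[Chapter~14]{BPR}. In particular, a point can be selected in each nonempty fiber of such a set by a map of complexity $\le B^C$. Also, given a function of complexity $\le B$ and a real number, any line splits into $B^C$ points and intervals on which the function is undefined, or is $C^1$ with derivative on one side of that number.
\item If $Z$ has complexity $\le B$ and dimension $<n$, its $\rho$-neighborhood meets $[-R,R]^n$, $R\ge1$, in measure at most $B^CR^{n-1}\rho$~\cite{W}. Applied to boundaries, this gives the same bound for any $\rho$-thin subset of $[-R,R]^n$ of complexity $\le B$.
\item The ordered eigenvalues of a Hermitian matrix of size $\le B$, with polynomial entries of degree $\le4$, have complexity $\le B^C$. This follows from Descartes' rule of signs.
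\end{enumerate}

\subsection{Avoiding thin sets}

\begin{lem}\label{lem:steep}
Let $R\ge1$ and let $S\subset Q\times[-R,R]^d$ have complexity $\le B$ and $\rho$-thin fibers $S_F$. For $1\le L\le L'$,
\[\big|\{F\in Q:F\xi\in S_F\text{ for some }\xi\in\Z^M,\ L\le|\xi|\le L'\}\big|\le B^C\big(R/L+(L')^M\rho\big).\]
\end{lem}

\begin{proof}
By symmetry it suffices to consider those $\xi$ with $\xi_j=|\xi|$ for a given $j$. Freeze all columns of $F$ except the $j$th, which we call $f$. Then $F\xi=\xi_jf+c_\xi$ with $c_\xi$ fixed. Set $r:=2\rho$ and
\begin{align*}
\Omega_\xi&:=\{f:(f,\xi_jf+c_\xi)\in S\},\\
\Omega&:=\{f:\exists y\ \exists a\ge L\ \forall|w|\le r,\ (f+w,y+aw)\in S\}.
\end{align*}
A point of $\Omega_\xi$ at distance $>r$ from $\partial\Omega_\xi$ lies in $\Omega$. By (F2), we get $|\bigcup_\xi\Omega_\xi|\le|\Omega|+B^C(L')^M\rho$.

Select witnesses $y(f),a(f)$ on $\Omega$ by (F1). Let $\Omega'$ be the set of interior points of $\Omega$ at which both are differentiable and $\|Dy\|\le L/2$. On each line, the components of $y$ are bounded by $R$ and have at most $B^C$ intervals of monotonicity. Thus $\int_\Omega\|Dy\|\le B^CR$, and $|\Omega\setminus\Omega'|\le B^CR/L$.

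Suppose that $\Omega'$ contains the closed ball of radius $r$ around some $f_0$. The continuous map $\Phi(w):=y(f_0-w)+a(f_0-w)w$ then sends $\{|w|\le r\}$ into $S_{f_0}$, and
\[(\Phi(w)-\Phi(0))\cdot w\ge\tfrac L2|w|^2.\]
By Brouwer's theorem its image contains a ball of radius $Lr/2\ge\rho$, a contradiction. Hence $\Omega'$ is $2r$-thin and $|\Omega'|\le B^C\rho$. Integrating over the frozen columns concludes the proof.
\end{proof}

\begin{lem}\label{lem:multi}
Let $S\subset Q\times\R^m\times[-R,R]^d$ have complexity $\le B$ and $\rho$-thin fibers $S_{F,z}$, with $\rho\le1\le R$. Let $p:=m+1$ and $B\vee R\le L_0'\le L_1\le L_1'\le\dots\le L_p\le L_p'$. Consider the set of $F\in Q$ for which there are $z$ and $\xi_1,\dots,\xi_p$ with $L_i\le|\xi_i|\le L_i'$ and $F\xi_i\in S_{F,z}$ for all $i$. Its measure is at most
\[\sum_{i=1}^p(L_{i-1}')^C/L_i+(L_p')^C\rho',\qquad\rho':=\rho^{1/(2dp)}.\]
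\end{lem}

\begin{proof}
Let $T_p:=\{(F,y_1,\dots,y_p):\exists z\ \forall i,\ y_i\in S_{F,z}\}$. Each point of $S_{F,z}$ is within $\rho$ of $\partial S_{F,z}$. Hence the fiber $(T_p)_F$ lies in the $p\rho$-neighborhood of
\[\{(y_1,\dots,y_p):\exists z\ \forall i,\ y_i\in\partial S_{F,z}\}.\]
This set has dimension at most $m+p(d-1)<pd$, so $|(T_p)_F|\le(BR)^C\rho$ by (F2).

For $i=p,\dots,1$, let $T_{i-1}$ be the set of $(F,y_1,\dots,y_{i-1})$ above which the fiber of $T_i$ is not $\rho'$-thin. All these sets have complexity $\le B^C$. If $F\in T_0$, Fubini's theorem gives $|(T_p)_F|\ge\rho^{1/2}/C$, and then the claimed bound exceeds $1$. So we may assume that $T_0$ is empty.

If $F$ is as in the statement, there is then $i\ge1$ such that $(F,F\xi_1,\dots,F\xi_i)\in T_i$ and $(F,F\xi_1,\dots,F\xi_{i-1})\notin T_{i-1}$. For each of the at most $(L'_{i-1})^C$ choices of $\xi_1,\dots,\xi_{i-1}$, apply Lemma~\ref{lem:steep} to
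\[\{(F,y):(F,F\xi_1,\dots,F\xi_{i-1},y)\in T_i,\ (F,F\xi_1,\dots,F\xi_{i-1})\notin T_{i-1}\},\]
whose fibers are $\rho'$-thin. Summing gives the result.
\end{proof}

\begin{lem}\label{lem:SD}
Let $M>d$. There is $r_1=r_1(d,M)$ such that, for almost every $F$, the group $F\Z^M$ is dense in $\R^d$ and the following holds. If $w\le d$ and $\xi_1,\dots,\xi_w\in\Lambda_\ell$ are linearly independent, then $|\sum_ia_iF\xi_i|\gtrsim\ell^{-r_1}|a|$ for all $a\in\R^w$. In particular, \emph{(D)} holds with $r_0=r_1$.
\end{lem}

\begin{proof}
Density follows from Kronecker's theorem. By adding coordinate vectors, we may assume $w=d$. Then $\det(F\xi_1,\dots,F\xi_d)$ is a nonzero integer polynomial of degree $d$ in $F$. Its modulus is therefore below $\e$ on a subset of $Q$ of measure $\lesssim\e^{1/d}$. By the Borel-Cantelli lemma, for almost every $F$, all these determinants are $\gtrsim\ell^{-d(Md+1)}$. Cramer's rule concludes.
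\end{proof}

\section{Multiscale analysis of the fibered operators}\label{sec:msa}

Throughout Sections~\ref{sec:msa}--\ref{sec:nf} we assume $M>d\ge2$, and $F$ satisfies Lemma~\ref{lem:SD}.

\subsection{Main result and structure of the proof}
Write $\Ac:=H(k)-E$. A \emph{solution} at $(k,E)$ is a sequence $\psi$ with $\|\psi\|_*<\infty$ and $\Ac\psi=0$. We measure resonances by
\[s_L(k,E):=\min\{\|\Ac\phi\|:\phi\in\ell^2(\Lambda_L),\ \|\phi\|=1\},\]
where $\phi$ is extended by zero and $\Ac\phi$ is not truncated. Let $\mu_a(k)$ be the ordered eigenvalues of the restriction of $H(k)$ to $\Lambda_L$. The function $s_L$ is nonincreasing in $L$ and $1$-Lipschitz in $E$, and
\begin{equation}\label{eq:dir}
\min_a|E-\mu_a(k)|\le s_L(k,E).
\end{equation}
By (F3), both $s_L$ and $\mu_a$ have complexity $\le L^C$ as functions of $(F,\lambda,k,E)$.

Let $K$ be a large integer depending on $d,M,\alpha$, and set
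\begin{gather*}
\gamma:=\tfrac\alpha2,\qquad\beta:=\tfrac\alpha4,\qquad J:=4d+7,\qquad A:=2K^J,\\
N_n:=2^{A^n},\qquad\delta_n:=e^{-N_{n-1}}.
\end{gather*}

\begin{prop}\label{prop:msa}
For almost every $F$ there is $\lambda_0>0$ such that the following holds for all $|\lambda|\le\lambda_0$.
\begin{enumerate}[(i)]
\item Let $0<b\le1$ and $c_b:=b\beta/A^2$. For $L$ large, depending on $b$, for all $E\in\R$, and on every line of $\R^d$, the set $\{k:s_L(k,E)\le e^{-L^b}\}$ has one-dimensional measure at most $e^{-L^{c_b}}$.
\item For $n$ large and all $k,E$, every solution $\psi$ at $(k,E)$ satisfies
\[s_{N_n}(k,E)\,|\psi(0)|\le\delta_n^2\,\|\psi\|_*.\]
\end{enumerate}
\end{prop}

We first introduce good sites. We then show that bad sites leave annuli free, and we use Cartan's lemma to pass from one scale to the next.

\subsection{Good sites}

\begin{defin}
The pair $(k,E)$ is \emph{$N$-good} if either $||k|^2-E|\ge1$, or
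\begin{equation}\label{eq:good}
|\phi(0)|^2\le e^{2N^\beta}\|\Ac\phi\|^2_{\ell^2(\Lambda_N)}+N^{-4M}\|\phi\|^2\qquad\text{for all }\phi\in\ell^2(\Lambda_{2N}).
\end{equation}
Otherwise it is \emph{$N$-bad}. Given $(k,E)$, a site $\xi$ is called $N$-good if $(k+F\xi,E)$ is.
\end{defin}

By (F3), goodness is a condition of complexity $\le N^{C(d,M)}$ on $(F,\lambda,k,E)$.

\begin{lem}\label{lem:good}
For $|\lambda|$ small and $N$ large, independently of each other, the following holds.
\begin{enumerate}[(i)]
\item If $L\ge N$ and $\phi$ is supported on $N$-good sites of $\Lambda_L$, then
\[\|\Ac\phi\|\ge e^{-N^\beta}L^{-M}\|\phi\|.\]
\item If $N^3\le L\le N^{A^2}$ and all sites with $L/12<|\xi|\le L$ are $N$-good, then for all $\phi$ with $\|\phi\|_*<\infty$,
\[s_L(k,E)\,|\phi(0)|\le e^{2N^\beta}\|\Ac\phi\|_{\ell^2(\Lambda_{2L})}+e^{-L^\gamma/4}\|\phi\|_*.\]
\end{enumerate}
\end{lem}

\begin{proof}
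\step1 Maximum principle.

If $0$ is good and $\|\phi\|_*<\infty$, then
\[|\phi(0)|\le e^{N^\beta}\|\Ac\phi\|_{\ell^2(\Lambda_N)}+\sum_\eta\pi(\eta)|\phi(\eta)|,\]
with
\[\pi(\eta):=|\lambda||\hat V(\eta)|+N^{-2M}\one_{|\eta|\le2N}+Ce^{2N^\beta-(|\eta|/2)^\alpha}\one_{|\eta|>2N}.\]
This is immediate if $||k|^2-E|\ge1$. Otherwise it follows from~\eqref{eq:good} applied to $\one_{\Lambda_{2N}}\phi$. The weight $\varphi(\eta):=\min(|\eta|/N,|\eta|^\gamma)$ is subadditive and equals $|\eta|^\gamma$ for $|\eta|\ge N^2$. For $|\lambda|$ small and $N$ large, it satisfies $\sum\pi e^\varphi\le\frac12$.

Let $\Sigma$ be a finite set of good sites, let $\eta\in\Sigma$, and put
\[h:=2e^{N^\beta}\|\Ac\phi\|_{\ell^2(\Sigma+\Lambda_N)},\qquad m:=\sup_\zeta e^{-\varphi(\zeta-\eta)}|\phi(\zeta)|<\infty.\]
For $\zeta\in\Sigma$, the above inequality at $\zeta$ gives $e^{-\varphi(\zeta-\eta)}|\phi(\zeta)|\le\frac12(h+m)$. Therefore
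\begin{equation}\label{eq:max}
|\phi(\eta)|\le m\le h+\sup_{\zeta\notin\Sigma}e^{-\varphi(\zeta-\eta)}|\phi(\zeta)|.
\end{equation}
Taking for $\Sigma$ the support of $\phi$ proves (i), since $2|\Lambda_L|^{1/2}\le L^M$.

\step2 Proof of (ii).

With $\chi:=\one_{\Lambda_{L/2}}$, we have
\[s_L|\phi(0)|\le\|\Ac\chi\phi\|\le\|\chi\Ac\phi\|+\|[W,\chi]\phi\|.\]
The decay of $\hat V$ gives
\[\|[W,\chi]\phi\|\lesssim\sum_{L/3\le|\eta|\le2L/3}|\phi(\eta)|+e^{-L^\gamma}\|\phi\|_*.\]
For $\eta$ in this sum, apply~\eqref{eq:max} with $\Sigma$ the good annulus. If $\zeta\notin\Sigma$, then $|\zeta-\eta|\ge L/4\ge N^2$ and $\langle\zeta\rangle\lesssim|\zeta-\eta|$. Hence
\[|\phi(\eta)|\lesssim e^{N^\beta}\|\Ac\phi\|_{\ell^2(\Lambda_{2L})}+L^Me^{-L^\gamma/2}\|\phi\|_*.\]
Summing over $\eta$ yields (ii).
\end{proof}

\subsection{Annuli without resonances}
For given $(F,\lambda,E)$, the induction hypothesis is as follows.
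\begin{enumerate}[\quad(P$_n$)]
\item[(P$_n$)] On every line of $\R^d$, the set of $k$ such that $(k,E)$ is $N_n$-bad has measure at most $\rho_n:=\exp(-N_n^{2\beta/A})$.
\end{enumerate}

\begin{lem}\label{lem:annulus}
Set $\ell_j:=N_{n+1}^{K^j}$, so that $\ell_J=N_{n+2}^{1/2}$. For almost every $F$ and all large $n$, the following holds for all $\lambda,E,k$. If \emph{(P$_n$)} holds, there is $0\le j<J$ such that all sites with $\ell_j<|\xi|\le\ell_{j+1}$ are $N_n$-good.
\end{lem}

\begin{proof}
Suppose that each of the $J$ annuli contains a bad site. Replace $k$ by $k+F\xi_0$, where $\xi_0$ is a bad site in the first one. Now $0$ is bad, and there are bad sites $\xi_1,\dots,\xi_{2d+3}$ with $\frac12\ell_{2i}\le|\xi_i|\le2\ell_{2i+1}$. Bad sites satisfy $||k+F\xi|^2-E|<1$, so
\begin{equation}\label{eq:sphere}
\big|2k\cdot F\xi_i+|F\xi_i|^2\big|<2.
\end{equation}

\step1 The first $d$ sites bound the momentum.

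Assume that $\xi_1,\dots,\xi_w$ are independent, with $w\le d$, and put $\ell:=\ell_{2w+1}$. By~\eqref{eq:sphere} and Lemma~\ref{lem:SD}, the projection of $k$ on the span of $F\xi_1,\dots,F\xi_w$ has length $\lesssim\ell^{r_1+2}$.

Suppose that $\xi_{w+1}$ lies in the span of $\xi_1,\dots,\xi_w$. Then~\eqref{eq:sphere} gives $|F\xi_{w+1}|\lesssim\ell^{r_1+2}$, and Lemma~\ref{lem:SD} gives $|\xi_{w+1}|\lesssim\ell^{2r_1+3}$. For $K$ large this contradicts $|\xi_{w+1}|\ge\frac12\ell^K$. By induction, $\xi_1,\dots,\xi_d$ are independent and $|k|\lesssim\ell_{2d+1}^{r_1+2}$. Using~\eqref{eq:sphere} again, $|F\xi_i|\le R:=\ell_{2d+1}^{r_1+3}$ for all $i$.

\step2 The other $d+3$ sites constrain $F$.

Put $z:=(k,E,\lambda)\in\R^{d+2}$. For $F\in Q$, let $S_{F,z}$ be the set
\[\{y\in[-R,R]^d:(k+y,E)\text{ is $N_n$-bad}\}\]
if this set is $\rho_n$-thin, and the empty set otherwise. This defines a set $S$ of complexity $\le N_n^C$. Under (P$_n$) the first alternative holds, so $F\xi_{d+i}\in S_{F,z}$ for $1\le i\le d+3$.

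Apply Lemma~\ref{lem:multi} with $L_0':=\ell_{2d+1}^C$, $L_i:=\frac12\ell_{2d+2i}$, and $L_i':=2\ell_{2d+2i+1}$. It confines $F$ to a set of measure at most
\[\sum_{i=1}^{d+3}\ell_{2d+2i-1}^{\,C-K}+N_{n+2}^C\,\rho_n^{1/C},\]
where $C$ depends only on $d,M$. For $K>C$ this is summable in $n$, and the Borel-Cantelli lemma applies.
\end{proof}

\subsection{Cartan's lemma}
We recall the scalar estimate~\cite[Lecture~11]{L}. Let $f$ be analytic with $|f|\le1$ on $\{|z|\le r\}$, and let $|f(z_1)|\ge e^{-Y}$ for some $|z_1|\le r/20$ and $Y\ge1$. Then the set of $t\in[-r/20,r/20]$ with $|f(t)|\le e^{-X}$ has measure at most $Cre^{-X/(CY)}$.

\begin{lem}\label{lem:cartan}
Let $P(z)$, $|z|\le r$, be an analytic family of linear maps from $\C^n$ to a Hilbert space, with smallest singular value $s(z)$. Let $\varsigma>0$ and $m,Y\ge1$. Assume that
\begin{enumerate}[$\bullet$]
\item $\|P(z)-P(0)\|\le\varsigma/2$ for $|z|\le r$;
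\item $\|P(0)\phi\|\ge\varsigma\|\phi\|$ on a subspace of codimension at most $m$;
\item $s(z_1)\ge\varsigma e^{-Y}$ for some $|z_1|\le r/20$.
\end{enumerate}
Then, for $X\ge3$,
\[\big|\{t\in[-r/20,r/20]:s(t)\le\varsigma e^{-X}\}\big|\le Cre^{-X/(CmY)}.\]
\end{lem}

\begin{proof}
The map $P(0)$ has $m'\le m$ singular values below $\varsigma$. If $m'=0$, the set is empty. Otherwise, split $\C^n$ into the singular directions with values $\ge\varsigma$ and $<\varsigma$. Split the target into the image of the first summand and its orthogonal complement. Then
\[P(z)=\begin{pmatrix}a&b\\c&e\end{pmatrix}=\begin{pmatrix}1&0\\ca^{-1}&1\end{pmatrix}\begin{pmatrix}a&0\\0&\Sigma\end{pmatrix}\begin{pmatrix}1&a^{-1}b\\0&1\end{pmatrix},\qquad\Sigma:=e-ca^{-1}b,\]
with $\|a^{-1}\|\le2/\varsigma$, $\|b\|,\|c\|\le\varsigma/2$, and $\|\Sigma\|\le2\varsigma$. The triangular factors and their inverses have norm at most $2$. So the smallest singular value $s'(z)$ of $\Sigma(z)$ satisfies
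\[\tfrac14\min(\varsigma/2,s')\le s\le4s'.\]
Let $I$ be an isometry from $\C^{m'}$ onto the range of $\Sigma(z_1)$, and set $f:=\det(I^*\Sigma/(2\varsigma))$. Then $|f|\le1$ and $|f(z_1)|\ge(e^{-Y}/8)^m$. Also, $s(t)\le\varsigma e^{-X}$ implies $|f(t)|\le2e^{-X}$. The scalar estimate concludes.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:msa}}
Fix $F$ as in Lemma~\ref{lem:annulus} and $n_0$ large. We show that (P$_n$) holds for all $n\ge n_0$, $E\in\R$, and $|\lambda|\le\lambda_0$. We parametrize lines as $p+t\nu$ with $|\nu|=1$ and $p\perp\nu$.

\step1 Initial scales.

Let $N\in\{N_{n_0},N_{n_0+1}\}$. If $\lambda_0$ is small enough, \eqref{eq:good} holds whenever $||k|^2-E|\ge e^{-N^\beta/2}$. On a line, $|k|^2-E=t^2+|p|^2-E$, so the remaining set has measure at most $3e^{-N^\beta/4}$. This proves (P$_{n_0}$) and (P$_{n_0+1}$).

\step2 (P$_n$) and (P$_{n+1}$) imply (P$_{n+2}$).

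Write $N,N',N''$ for $N_n,N_{n+1},N_{n+2}$, and fix a line. For $0\le j<J$, put $\ell:=\ell_j$ and $L:=\ell_{j+1}=\ell^K$. Let $Z_j$ be the set of $t$ such that, at $k=p+t\nu$, the $j$th annulus consists of $N$-good sites and $s_L(k,E)\le e^{-L^\beta}$.

If the $j$th annulus is good and $s_L>e^{-L^\beta}$, Lemma~\ref{lem:good}(ii) gives
\[|\phi(0)|\le e^{L^\beta+2N^\beta}\|\Ac\phi\|_{\ell^2(\Lambda_{2L})}+e^{L^\beta-L^\gamma/4}\|\phi\|.\]
Since $N'\le L\le(N'')^{1/2}$, this implies~\eqref{eq:good} at scale $N''$. By Lemma~\ref{lem:annulus}, it thus suffices to prove
\begin{equation}\label{eq:Zj}
|Z_j|\le\tfrac1J\rho_{n+2}=\tfrac1J\exp(-(N')^{2\beta}).
\end{equation}

The derivative of $H(p+t\nu)$ in $t$ is multiplication by $2(t+\nu\cdot F\xi)$. On each of the half-lines $\pm t\ge CL$, the eigenvalues $\mu_a$ on $\Lambda_L$ are therefore monotone with slope at least $1$ in modulus. By~\eqref{eq:dir}, these half-lines contribute at most $4|\Lambda_L|e^{-L^\beta}$ to $|Z_j|$.

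Now let $t_0\in Z_j$ with $|t_0|\le CL$. Set $\varsigma:=e^{-N^\beta}L^{-M}$ and $r:=\varsigma L^{-2}$. Let $P(z)$ be the restriction to $\ell^2(\Lambda_L)$ of $H(p+(t_0+z)\nu)-E$, a polynomial in $z$. We check the three assumptions of Lemma~\ref{lem:cartan}.
\begin{enumerate}[$\bullet$]
\item For $|z|\le r$ we have $\|P(z)-P(0)\|\le CLr\le\varsigma/2$.
\item By Lemma~\ref{lem:good}(i), $\|P(0)\phi\|\ge\varsigma\|\phi\|$ if $\phi$ vanishes on $\Lambda_\ell$. So we may take $m:=|\Lambda_\ell|$.
\item By (P$_{n+1}$), the set of $t$ for which some site of $\Lambda_L$ is $N'$-bad has measure at most $|\Lambda_L|e^{-N^{2\beta}}<r/10$. Hence some point of $[t_0-r/20,t_0+r/20]$ avoids it. At that point Lemma~\ref{lem:good}(i) gives $s_L\ge e^{-2(N')^\beta}$. So we may take $Y:=2(N')^\beta$.
\end{enumerate}
Take $X:=L^\beta/2$. Since $N'\le\ell=L^{1/K}$, we have $X/(CmY)\ge L^{\beta/2}$ for $K$ large. Cover $Z_j\cap[-CL,CL]$ by intervals of radius $r/20$, centered in this set and of total length $\lesssim L$. Lemma~\ref{lem:cartan} yields $|Z_j|\lesssim Le^{-L^{\beta/2}}$. As $L\ge(N')^K$, this proves~\eqref{eq:Zj}.

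\step3 Conclusion.

For (i), choose $n$ with $N_n\le L^b<N_{n+1}$. By Lemma~\ref{lem:good}(i), if $s_L\le e^{-L^b}$, then $\Lambda_L$ contains an $N_n$-bad site. On a line this happens on a set of measure at most
\[|\Lambda_L|\rho_n\le|\Lambda_L|\exp(-L^{2c_b})\le\exp(-L^{c_b}).\]
For (ii), apply Lemma~\ref{lem:annulus} at step $n-2$, and then Lemma~\ref{lem:good}(ii). This gives $L\in[N_{n-1}^K,N_n]$ such that
\[s_{N_n}|\psi(0)|\le s_L|\psi(0)|\le e^{-L^\gamma/4}\|\psi\|_*\le\delta_n^2\|\psi\|_*.\]
This completes the proof.\qed

\section{Localization of the fibered operators}\label{sec:loc}

\subsection{Double resonances}
We may assume that $1/\lambda_0$ is an integer. The next lemma is where $d\ge2$ is used.

\begin{lem}\label{lem:double}
Let $X_n'$ be the set of $|k|\le N_n$ for which there are $E$ and $\xi$ with
\[N_{n+1}\le|\xi|\le N_{n+2},\qquad s_{N_n}(k,E)\le\delta_n,\qquad s_{N_n}(k+F\xi,E)\le\delta_n.\]
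There is $c=c(d,M,\alpha)\in(0,1)$ such that, for almost every $F$, all large $n$, and all $|\lambda|\le\lambda_0$, we have $|X_n'|\le\exp(-N_n^c)$.
\end{lem}

\begin{proof}
Write $N:=N_n$ and $\delta:=\delta_n=\exp(-N^{1/A})$, and let $\mu_a$ be the eigenvalues on $\Lambda_N$. Set
\[\tau:=\delta^{1/5},\qquad b:=\tfrac1{2A},\qquad\rho:=8\exp(-N^{c_b}).\]
Define
\[D(\lambda,y,a,a'):=\{|k|\le N:s_N(k,\mu_a(k))\le2\delta,\ |\mu_a(k)-\mu_{a'}(k+y)|\le2\delta\}.\]
This set is empty unless $|y|\lesssim N$. Let $Y_F$ be the set of $y\in[-N^2,N^2]^d$ such that $D(\lambda,y,a,a')$ contains a ball of radius $\rho$ for some $|\lambda|\le\lambda_0$ and some $a,a'$. The set $\{(F,y):y\in Y_F\}$ has complexity $\le N^{C(d,M)}$.

\step1 If $F$ satisfies Proposition~\ref{prop:msa}, then $Y_F$ is $\tau$-thin.

Otherwise, since $d\ge2$, the set $Y_F$ contains $\gtrsim\tau^{-6}$ points at mutual distances between $\tau^4$ and $2\tau$. Sort them according to $(a,a')$, to the center of the ball up to an error $\rho/2$, and to $\lambda$ up to an error $\tau^5$. The number of classes is at most $N^C\rho^{-d}\tau^{-5}\le\tau^{-11/2}$. So two of the points, $y$ and $y+w$, are in the same class.

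Let $\lambda$ and $k_0$ be the coupling and the center associated with $y$. The ball $\mathcal U$ of radius $\rho/2$ around $k_0$ lies in both sets $D$. The eigenvalues are uniformly Lipschitz in the coupling. Hence, at coupling $\lambda$ and for $k,k+w\in\mathcal U$,
\[\mu_a(k+w)=\mu_{a'}(k+w+y)+O(\delta)=\mu_a(k)+O(\tau^5).\]
Iterate this $\lfloor\rho/(3|w|)\rfloor\le\tau^{-4}$ times from $k_0$. The restriction of $H(k)$ to $\Lambda_N$ is $CN$-Lipschitz in $k$ on $\{|k|\le N\}$. We thus get $\mu_a(k)=\mu_a(k_0)+O(N\tau)$ on a segment in $\mathcal U$ of length at least $\rho/4$. On this segment,
\[s_N(k,\mu_a(k_0))\le CN\tau\le e^{-N^b}.\]
This contradicts Proposition~\ref{prop:msa}(i).

\step2 Conclusion.

Fix a value of $\lambda_0$, and apply Lemma~\ref{lem:steep} to $\{(F,y):y\in Y_F,\ Y_F\text{ is $\tau$-thin}\}$. The set of $F\in Q$ such that $Y_F$ is $\tau$-thin and contains some $F\xi$ with $N_{n+1}\le|\xi|\le N_{n+2}$ has measure at most
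\[N^C\big(N^{2-A}+N^{MA^2}\tau\big).\]
This is summable in $n$, and $\lambda_0$ takes countably many values. So, for almost every $F$ and large $n$, no such $F\xi$ belongs to $Y_F$.

All the sets $D(\lambda,F\xi,a,a')$ are then $\rho$-thin, and have measure at most $N^C\rho$ by (F2). By~\eqref{eq:dir} they cover $X_n'$. There are polynomially many of them in $N$, so the claim holds with $c:=c_b/2$.
\end{proof}

\subsection{Decay of solutions}
From now on, $F$ satisfies all the preceding statements and $|\lambda|\le\lambda_0$.

\begin{prop}\label{prop:loc}
Let $\sigma:=c/(2A^3)$. For large $L$ there are Borel sets $X_L$, nonincreasing in $L$, with $|X_L|\le e^{-L^\sigma}$ and with the following property. Let $|k|\le L^\sigma$ and $k\notin X_L$. Assume that some nonzero solution $\psi_1$ at $(k,E)$ satisfies $|\psi_1(0)|\ge e^{-L^\sigma}\|\psi_1\|_*$. Then every solution $\psi$ at $(k,E)$ satisfies
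\begin{equation}\label{eq:decay}
|\psi(\xi)|\le e^{-|\xi|^\sigma}\|\psi\|_*\qquad\text{for all }|\xi|\ge L.
\end{equation}
\end{prop}

\begin{proof}
Choose $m$ with $N_{m+1}\le L<N_{m+2}$, and set $X_L:=\bigcup_{n\ge m}X_n'$. The measure bound follows from Lemma~\ref{lem:double}. Given $|\xi|\ge L$, choose $n\ge m$ with $N_{n+1}\le|\xi|<N_{n+2}$. Then $N_{n-1}\ge|\xi|^{1/A^3}$.

Proposition~\ref{prop:msa}(ii) for $\psi_1$ gives $s_{N_n}(k,E)\le\delta_n^2e^{L^\sigma}\le\delta_n$. As $k\notin X_n'$, it follows that $s_{N_n}(k+F\xi,E)>\delta_n$. The same proposition for $\psi(\cdot+\xi)$ now gives $|\psi(\xi)|\le\delta_n\langle\xi\rangle^M\|\psi\|_*$, which implies~\eqref{eq:decay}.
\end{proof}

Let $\Gamma$ be the set of $k$ such that $k+F\eta\notin\bigcap_LX_L$ for all $\eta\in\Z^M$. It has full measure and is invariant under $F\Z^M$. Let $k\in\Gamma$. After a shift, Proposition~\ref{prop:loc} applies to any nonzero solution for $L$ large. Hence all solutions are $O(e^{-|\xi|^\sigma})$ and are eigenvectors. Eigenspaces are finite-dimensional, since~\eqref{eq:decay} forces a solution that vanishes on $\Lambda_L$ to vanish identically.

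The weight $\langle\xi\rangle^{-M}$ is square-summable. So, by the Shnol'-Berezanski\u\i{} theorem~\cite{Ber}, a nonzero solution exists for spectrally almost every $E$. Therefore $H(k)$ has pure point spectrum for all $k\in\Gamma$.

\subsection{A covariant eigenbasis}
Let $k\in\Gamma$ and let $\Pi$ be an eigenprojection of $H(k)$. Let $\xi$ be the lexicographically first maximizer of $\|\Pi\one_\xi\|$, and set $\psi:=\Pi\one_\xi/\|\Pi\one_\xi\|$. We call $\xi$ the \emph{center} of $\psi$; note that $\psi(\xi)=\max|\psi|$. Remove $\psi$ from the range of $\Pi$ and repeat.

This produces an orthonormal eigenbasis $\Bf(k)$, and the construction commutes with shifts. It is Borel: eigenprojections are Borel in $(k,E)$, being strong limits of rescaled resolvents, and the Lusin-Novikov theorem enumerates the eigenvalues by Borel functions of $k$.

\begin{lem}\label{lem:tail}
For $L$ large and $k\in\Gamma\setminus X_L$ with $|k|\le L^\sigma$,
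\begin{equation}\label{eq:tail}
\sum_{\psi\in\Bf(k)\,:\,|\psi(0)|<e^{-L^\sigma}}|\psi(0)|^2\le e^{-L^\sigma}.
\end{equation}
Moreover, for all $R>0$,
\begin{equation}\label{eq:dynloc}
\sum_\eta\int_{|k|\le R}\ \sum_{\psi\in\Bf(k)}|\psi(0)\psi(\eta)|\,dk<\infty.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:decay}, a basis vector with $|\psi(0)|\ge e^{-L^\sigma}$ has at least half of its mass in $\Lambda_L$. There are thus at most $2|\Lambda_L|$ of them. Using this at the scales $2^{j+1}L$, we bound the sum in~\eqref{eq:tail} by
\[\sum_{j\ge0}2|\Lambda_{2^{j+1}L}|\,e^{-2(2^jL)^\sigma}\le e^{-L^\sigma}.\]
The integrand in~\eqref{eq:dynloc} is always at most $1$. Take $L=|\eta|$ large. For $k\notin X_L$, the above count, \eqref{eq:decay}, and~\eqref{eq:tail} bound the integrand by $2|\Lambda_L|e^{-L^\sigma}+e^{-L^\sigma/2}$. Since $|X_L|\le e^{-L^\sigma}$, the claim follows.
\end{proof}

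\section{Exact normal form}\label{sec:nf}

\subsection{Labelling of Bloch waves}
Let $\Gc$ be the set of $k\in\Gamma$ with $|k|\le1/|\lambda|$ such that some $\psi\in\Bf(k)$ has $|\psi(0)|^2>\frac12$. This $\psi$ is unique and is centered at $0$.

\begin{lem}\label{lem:label}
There is a measurable choice of $\psi_k\in\Bf(k)$ such that $|\psi_k(0)|^2>\frac12$ on $\Gc$ and, for almost every $k$, the family $(\psi_{k+F\eta}(\cdot-\eta))_{\eta\in\Z^M}$ enumerates $\Bf(k)$ without repetition.
\end{lem}

\begin{proof}
Enumerate the basis vectors centered at $0$ by Borel maps $k\mapsto\psi_k^j$, defined on sets $\Gamma_j$. By covariance,
\[\sum_j|\Gamma_j|=\sum_{j,\xi}\int_{\Gamma_j}|\psi_k^j(\xi)|^2dk=\int_{\R^d}\sum_{\psi\in\Bf(p)}|\psi(0)|^2dp=\infty.\]
It suffices to find a bijection, up to null sets, from $\bigsqcup_j\Gamma_j$ to $\R^d$, of the form $(j,k)\mapsto k+F\eta(j,k)$, with $\eta=0$ for the vectors that define $\Gc$. We then set $\psi_{k+F\eta}:=\psi_k^j(\cdot+\eta)$.

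We use Hopf's exhaustion argument. As $\Gc$ is bounded, the parts left to match both have infinite measure. Cut each of them into sets of measure $1$, and pair these sets. Within a pair, run through all $(j,\eta)$, each time matching every unmatched $(j,k)$ for which $k+F\eta$ is still free. The two remainders have equal measure. If it were positive, the density of $F\Z^M$ would give a translation producing an overlap of positive measure. This is excluded by construction.
\end{proof}

Let $E_k$ be the eigenvalue of $\psi_k$, and define
\begin{gather*}
\kappa_\lambda(k):=E_k-|k|^2,\qquad\Psi_{k,\lambda}(\omega):=\sum_\xi\psi_k(\xi)e^{i\xi\cdot\omega},\\
v(k):=2\sum_\xi(k+F\xi)|\psi_k(\xi)|^2.
\end{gather*}
Call a compact set $\Cc\subset\Gamma$ \emph{regular} if, on $\Cc$, the map $k\mapsto(E_k,\psi_k)\in\R\times\ell^2$ is continuous and $|\psi_k(\xi)|\le C_\Cc e^{-|\xi|^\sigma}$. By Lusin's theorem, an increasing sequence of regular sets covers almost all of $\R^d$. Let $\mathcal D$ be the space of functions $g$ with $\hat g$ bounded and supported in a regular set. It is a core for $\Lc_0+\Kc_\lambda$. On $\mathcal D$ we have $\Tc_\lambda g=\Sc[\hat g\psi]$.

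\subsection{Proof of Theorem~\ref{th:main}(i)}
For $g\in\mathcal D$, the Fourier transform of $\Tc_\lambda g$ at $p$ is $\sum_\xi\psi_{p-F\xi}(\xi)\,\hat g(p-F\xi)$. Expanding the square and using Lemma~\ref{lem:label},
\[\|\Tc_\lambda g\|^2=\sum_\eta\int\overline{\hat g(k)}\,\hat g(k+F\eta)\,\big\langle\psi_k,\psi_{k+F\eta}(\cdot-\eta)\big\rangle\,d^*k=\|g\|^2.\]
So $\Tc_\lambda$ extends to an isometry.

Let $\hat f$ be bounded with compact support. The Fourier transform of $\Tc_\lambda^*f$ at $k$ is $\sum_\xi\overline{\psi_k(\xi)}\hat f(k+F\xi)$. Expand the square and substitute $p=k+F\xi$. By Lemma~\ref{lem:label},
\[\|\Tc_\lambda^*f\|^2=\sum_\eta\int\overline{\hat f(p)}\,\hat f(p+F\eta)\sum_{\psi\in\Bf(p)}\psi(0)\overline{\psi(\eta)}\,d^*p=\|f\|^2.\]
The rearrangement is justified by~\eqref{eq:dynloc}. Hence $\Tc_\lambda$ is unitary. Finally, \eqref{eq:S} gives $\Lc_\lambda\Tc_\lambda=\Tc_\lambda(\Lc_0+\Kc_\lambda)$ on the core $\mathcal D$, and (i) follows.\qed

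\subsection{Group velocities and proof of Theorem~\ref{th:main}(ii)}
Let $\psi,\psi'$ be decaying eigenvectors of $H(k),H(k')$, with eigenvalues $E,E'$. Then
\begin{equation}\label{eq:HF}
(E'-E)\langle\psi',\psi\rangle=(k'-k)\cdot\langle\psi',(k+k'+2F\xi)\psi\rangle.
\end{equation}
In particular, if $k,k'$ lie in a regular set $\Cc$ and $\|\psi_k-\psi_{k'}\|\le\frac12$,
\begin{equation}\label{eq:C1}
|E_{k'}-E_k-(k'-k)\cdot v(k)|\lesssim_\Cc|k'-k|\big(|k'-k|+\|\psi_{k'}-\psi_k\|\big).
\end{equation}

\begin{lem}\label{lem:vel}
The first component $v_1(k)$ is nonzero for almost every $k$.
\end{lem}

\begin{proof}
Let $\Cc$ be regular. Let $Z$ be the set of points of $\Cc$ with $v_1=0$ on a given line parallel to the first axis. By Fubini's theorem, it suffices to show $|Z|=0$. Let $N$ be large, and set
\[\e:=e^{-N^\sigma/2},\qquad\tau:=e^{-N^b},\qquad b:=\frac{\sigma}{2(1+M/\sigma)}.\]
Truncating $\psi_k$ shows that $s_N(k,E_k)\le\e$ on $\Cc$. By~\eqref{eq:dir}, $Z$ is the union of the sets $Z_a:=\{k\in Z:|E_k-\mu_a(k)|\le\e\}$, where $\mu_a$ are the eigenvalues on $\Lambda_N$. By (F1), we can split a bounded segment containing $Z$ into at most $N^C$ points and intervals $I$. On each $I$, the function $\mu_a$ is $C^1$, and either $|\mu_a'|\le\tau$ or $|\mu_a'|\ge\tau$ throughout.

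In the first case, there is a constant $E$ such that $s_N(k,E)\lesssim\tau$ on $Z_a\cap I$. Proposition~\ref{prop:msa}(i) gives $|Z_a\cap I|\le\exp(-N^{c_{b/2}})$.

In the second case, we use the uniform decay of the $\psi_k$. It allows us to cover $\{\psi_k:k\in\Cc\}$ by at most
\[\exp(C|\log\tau|^{1+M/\sigma})=\exp(CN^{\sigma/2})\]
sets of diameter $\tau^2$. We also cut $I$ into $\lesssim\tau^{-2}$ pieces of length at most $\tau^2$. Let $k,k'\in Z_a$ lie in the same piece, with $\psi_k,\psi_{k'}$ in the same set of the covering. By~\eqref{eq:C1},
\[\tau|k-k'|-2\e\le|E_k-E_{k'}|\le C\tau^2|k-k'|,\]
so $|k-k'|\le4\e/\tau$. Hence $|Z_a\cap I|\lesssim\e\tau^{-3}\exp(CN^{\sigma/2})$.

Summing over $a$ and $I$ and letting $N\uparrow\infty$, we get $|Z|=0$.
\end{proof}

Let $\Cc$ be regular and $j\ge1$, and intersect $\{k\in\Cc:|v_1(k)|\ge1/j\}$ with a line parallel to the first axis. On this intersection, \eqref{eq:C1} gives $|E_k-E_{k'}|\ge|k-k'|/(2j)$ for nearby points. By Lemma~\ref{lem:vel} and Fubini's theorem, the preimage of a null set under $k\mapsto E_k$ is therefore null. So $\Lc_0+\Kc_\lambda$ has purely absolutely continuous spectrum, and so does $\Lc_\lambda$ by (i).\qed

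\subsection{Proof of Corollary~\ref{cor:ball}}
We take $v_\lambda:=v$. Fix $\vartheta\in\R^d$, and set $\phi_k:=\vartheta\cdot(2(k+F\xi)-v(k))\psi_k$.

\step1 Approximate correctors.

Let $k$ be a density point of a regular set $\Cc$. Let $\tilde\psi\perp\psi_k$ be an eigenvector of $H(k)$ with eigenvalue $E_k$. Apply~\eqref{eq:HF} to $\tilde\psi$ and $\psi_{k'}$, divide by $|k'-k|$, and let $k'\to k$ in $\Cc$ with any prescribed limiting direction. By~\eqref{eq:C1}, the left-hand side tends to $0$. Hence $\langle\psi_k,(k+F\xi)\tilde\psi\rangle=0$.

Since also $\phi_k\perp\psi_k$, the vector $\phi_k$ is orthogonal to the whole eigenspace, that is, to all solutions at $(k,E_k)$. By the Hahn-Banach theorem, for each $\e>0$ there is a finitely supported $\chi_k$ such that
\begin{equation}\label{eq:corr}
\big\|\langle\xi\rangle^M\big(\phi_k+(H(k)-E_k)\chi_k\big)\big\|\le\e.
\end{equation}
We can choose $\chi_k$ measurably from a countable family.

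\step2 Conclusion.

Put $h:=\vartheta/t$ and $\Lc^h:=e^{-ih\cdot x}\Lc_\lambda e^{ih\cdot x}$. This operator satisfies~\eqref{eq:S} with $H(k+h)$ in place of $H(k)$. We claim that, for all $g\in\Ld^2$,
\begin{equation}\label{eq:avg}
e^{-it\Lc^h}\Tc_\lambda g-\Tc_\lambda e^{-it(\Lc_0+\Kc_\lambda)}e^{-i\vartheta\cdot v(-i\nabla)}g\to0\qquad\text{as }t\uparrow\infty.
\end{equation}
Given $\e$, after changing $g$ by at most $\e$ in norm, we may assume that $g\in\mathcal D$ and that $\chi_k$ takes finitely many values on $\{\hat g\ne0\}$. Then
\[\big(H(k+h)-E_k-h\cdot v(k)\big)\big(\psi_k+\tfrac1t\chi_k\big)=\tfrac1t\big(\phi_k+(H(k)-E_k)\chi_k\big)+O(t^{-2}),\]
in the norm used in~\eqref{eq:corr}. Apply Duhamel's formula on $[0,t]$ to
\[s\mapsto\Sc\big[e^{-is(E_k+h\cdot v(k))}\hat g(k)(\psi_k+\tfrac1t\chi_k)\big].\]
By~\eqref{eq:S} and~\eqref{eq:corr}, the difference in~\eqref{eq:avg} has norm at most $C\e\|g\|+O(1/t)$. This proves the claim.

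As $e^{-ih\cdot x}u^\circ\to u^\circ$, we deduce for $g=\Tc_\lambda^{-1}u^\circ$ that
\[\int e^{i\vartheta\cdot x/t}|u_\lambda^t|^2dx=\big\langle e^{-it\Lc^h}e^{-ih\cdot x}u^\circ,e^{-it\Lc_\lambda}u^\circ\big\rangle\to\int e^{i\vartheta\cdot v(k)}|\hat g(k)|^2d^*k.\]
L\'evy's continuity theorem gives the first assertion. For Schwartz data and a potential with bounded derivatives of all orders, $\sup_{t\ge1}M_m^t(u_\lambda)<\infty$ for every $m$; see~\cite{O} and~\cite[Section~5]{DGS}. By uniform integrability, $M_m^t(u_\lambda)\to\||v|^m\hat g\|_{\Ld^2(d^*k)}$. This limit is finite, and it is positive by Lemma~\ref{lem:vel}.\qed

\section{Stability of the Schr\"odinger flow}\label{sec:stab}

Up to Section~\ref{sec:perp}, we only assume (QP) and (D), with $d\ge1$. Changing the sign of $V$ if needed, we take $0<\lambda\ll1$. Set
\[L:=\lambda^{-\e},\qquad s_0:=M+r_0+1,\qquad D_\xi(k):=|k+F\xi|^2-|k|^2,\qquad b_\xi:=C_1|\xi|^{-s_0}.\]
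Here $\e=\e(d,M,r_0)>0$ is small, and $C_1$ is so large that
\begin{equation}\label{eq:C1choice}
\sum_{\xi\ne0}e^{|\xi|^\gamma}|\hat V(\xi)|/b_\xi\le\tfrac1{40}.
\end{equation}
We normalize $|\hat u^\circ|\le\langle k\rangle^{-q}$ with $q\ge d+1/\e$, and we set $d\mf:=\langle k\rangle^{-2q}dk$.

\subsection{Non-resonant momenta}
Let $\Lambda':=\Lambda_L\setminus\{0\}$. Let $\Oc$ be the set of $|k|\le L$ such that $|D_\xi|\ge\lambda b_\xi$ for all $\xi\in\Lambda'$, and such that $|D_\xi|<\lambda^{2/3}$ for at most one $\xi\in\Lambda'$. When this site exists, we denote it by $\xi^*$.

\begin{lem}\label{lem:O}
We have $\mf(\R^d\setminus\Oc)\lesssim\lambda$. Moreover, for $\xi\in\Lambda'$,
\[\int_\Oc\lambda^2D_\xi^{-2}\,d\mf\lesssim\lambda|\xi|^{s_0+r_0}.\]
\end{lem}

\begin{proof}
The function $D_\xi$ is affine with gradient $2F\xi$, and the one- and two-dimensional marginals of $\mf$ have bounded densities. This gives the integral bound. It also shows that the first condition on the $D_\xi$'s removes a mass $\lesssim\lambda\sum_\xi b_\xi|\xi|^{r_0}\lesssim\lambda$. The region $|k|>L$ has mass $\lesssim\lambda$ as well.

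For the second condition, let $\xi\ne\xi'$ in $\Lambda'$. Write $a:=F\xi$ and $F\xi'=ta+a^\perp$ with $a^\perp\perp a$. If $|D_\xi|,|D_{\xi'}|<\lambda^{2/3}$ at some $|k|\le L$, then
\[D_{\xi'}-tD_\xi=2k\cdot a^\perp+t(t-1)|a|^2+|a^\perp|^2=O(L^{r_0+1}\lambda^{2/3}).\]
Suppose that $|a^\perp|\le L^{-2r_0-2}$. Then (D) for $\xi'$ and $\xi'-\xi$ gives $|t(t-1)||a|^2\gtrsim L^{-2r_0}$, which contradicts this identity. So $|a^\perp|>L^{-2r_0-2}$, and $k$ lies in two orthogonal slabs of width at most $L^C\lambda^{2/3}$. Summing over all pairs, we remove a mass at most $L^C\lambda^{4/3}\le\lambda$.
\end{proof}

\subsection{Finite-volume Bloch waves}
Let $k\in\Oc$. Set $\kappa_0:=\frac12|D_{\xi^*}|$ if $\xi^*$ exists, and $\kappa_0:=\frac12\lambda^{2/3}$ otherwise. In both cases $\kappa_0\gtrsim\lambda L^{-s_0}$. For real $|\kappa|\le\kappa_0$, define
\[G^\kappa:=-\lambda\one_{\Lambda'}(D_\xi-\kappa)^{-1}W,\qquad\|\phi\|_\gamma:=\sum_\xi e^{|\xi|^\gamma}|\phi(\xi)|.\]

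\begin{lem}\label{lem:fv}
The operators $G^\kappa$ and $(1-G^\kappa)^{-1}$ have norm $\lesssim L^{s_0}$, both on $\ell^1$ and for $\|\cdot\|_\gamma$. The vector $\phi^\kappa:=(1-G^\kappa)^{-1}\one_0$ is supported in $\Lambda_L$ and satisfies
\begin{equation}\label{eq:phi}
\phi^\kappa(0)=1,\qquad\|\phi^\kappa-\one_0\|_\gamma\le\tfrac1{10},\qquad|\phi^\kappa(\xi)|\lesssim\frac{\lambda e^{-|\xi|^\gamma}}{|D_\xi|}\quad\text{on }\Lambda'.
\end{equation}
Moreover, there is $\kappa=\kappa(k)$, measurable in $k$ and with $|\kappa|\le\kappa_0/2$, such that
\begin{equation}\label{eq:defect}
\big|\big((H(k)-|k|^2-\kappa)\phi^\kappa\big)(\xi)\big|\lesssim\one_{|\xi|>L}\,e^{-|\xi|^\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Write $G^\kappa=G_1+G_2$, where $G_1$ is the row indexed by $\xi^*$, if any. In both norms, $\|G_1\|\lesssim L^{s_0}$ and $\|G_2\|\lesssim\lambda^{1/3}$. Since $\hat V(0)=0$, we have $G_1^2=0$. Hence $\|(G^\kappa)^2\|\lesssim L^{s_0}\lambda^{1/3}$, and
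\[(1-G^\kappa)^{-1}=(1+G^\kappa)\big(1-(G^\kappa)^2\big)^{-1}=1+G^\kappa+O(L^{2s_0}\lambda^{1/3}).\]
By~\eqref{eq:C1choice}, $\|G^\kappa\one_0\|_\gamma\le\frac1{20}$. This gives the first two claims in~\eqref{eq:phi}. The third follows from the equation $(D_\xi-\kappa)\phi^\kappa=-\lambda W\phi^\kappa$ on $\Lambda'$.

The eigenvalue equation at the origin reads $\kappa=f(\kappa):=\lambda(W\phi^\kappa)(0)$. The function $f$ is continuous. It is real, being a Schur complement of a Hermitian matrix. By~\eqref{eq:phi},
\[|f|\le\lambda|\hat V(\xi^*)|+C\lambda^{4/3},\]
where the first term is absent if there is no $\xi^*$. By~\eqref{eq:C1choice} and the definition of $\kappa_0$, this is at most $\kappa_0/2$. Let $\kappa(k)$ be the smallest fixed point of $f$. The eigenvalue equation then holds on $\Lambda_L$. Outside $\Lambda_L$ the defect is $\lambda W\phi^\kappa$, and~\eqref{eq:defect} follows.
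\end{proof}

\subsection{Proof of Theorem~\ref{th:dioph}}\mbox{}

\step1 Proof of (i).

Let $\kappa_\lambda:=\kappa(k)$ on $\Oc$ and $\kappa_\lambda:=0$ elsewhere, and set
\[\Phi^t:=\Sc\big[\one_\Oc(k)\,e^{-it(|k|^2+\kappa(k))}\hat u^\circ(k)\,\phi^{\kappa(k)}\big].\]
By~\eqref{eq:S}, \eqref{eq:phi}, and Lemma~\ref{lem:O}, we have $\|\Phi^t-U_\lambda^t\|\lesssim\lambda^{1/2}$ for all $t$. By~\eqref{eq:defect} and Duhamel's formula, $\|\Phi^t-e^{-it\Lc_\lambda}\Phi^0\|\lesssim|t|e^{-L^\gamma/2}$. Since $U_\lambda^0=u^\circ$,
\[\|u^t_\lambda-U^t_\lambda\|\lesssim\lambda^{1/2}+|t|e^{-L^\gamma/2}.\]
The claim follows with $\theta:=\e\gamma/2$.

\step2 Proof of (ii).

Choose $\xi_0\ne0$ with $\hat V(\xi_0)\ne0$, and put $a:=F\xi_0$. As $F$ is injective on $\Z^M$, there is $0<r<|a|/2$ such that
\[\sum_{\xi\ne\xi_0\,:\,|F\xi-a|\le2r}|\hat V(\xi)|\le\tfrac14|\hat V(\xi_0)|.\]
Let $\hat u^\circ$ be the indicator of $\Sigma:=\{k:|k+a/2|\le r,\ |D_{\xi_0}(k)|\le\lambda\}$. Then $\|u^\circ\|\gtrsim\lambda^{1/2}$. The sets $\Sigma$ and $\Sigma+a$ are disjoint, so $\hat U_\lambda^t$ vanishes on $\Sigma+a$ for every symbol. By Duhamel's formula,
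\[u^t_\lambda=e^{it\triangle}u^\circ-i\lambda\int_0^te^{i(t-s)\triangle}Ve^{is\triangle}u^\circ\,ds+O\big((\lambda t)^2\|u^\circ\|\big).\]
Let $0<\lambda t\le1$, and consider the Fourier transform of the second term on $\Sigma+a$. The mode $\xi_0$ contributes at least $\frac12\lambda t|\hat V(\xi_0)|$ in modulus. The other modes contribute at most $\frac14\lambda t|\hat V(\xi_0)|$. Hence
\[\|u_\lambda^t-U_\lambda^t\|\ge\big(\tfrac14\lambda t|\hat V(\xi_0)|-C(\lambda t)^2\big)\|u^\circ\|.\]
It remains to choose $\lambda t$ equal to a small constant.\qed

\subsection{Proof of Theorem~\ref{th:main}(iii)}\label{sec:perp}
We return to the setting of Section~\ref{sec:nf}, where (D) holds with $r_0=r_1$. We decrease $\lambda_0$ so that the preceding results apply with $L=\lambda^{-\e}$. Take $q:=d+1/(\e\sigma)$ and set
\[\Oc':=\{k\in\Oc\cap\Gamma:|k|\le L^\sigma,\ k\notin X_L\}.\]
By Lemma~\ref{lem:O} and Proposition~\ref{prop:loc}, we have $\mf(\R^d\setminus\Oc')\lesssim\lambda$.

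\step1 The exact Bloch waves are close to plane waves.

Let $k\in\Oc'$, and let $\Pi$ be the spectral projection of $H(k)$ on $[|k|^2-\kappa_0,|k|^2+\kappa_0]$. By~\eqref{eq:defect}, we have $\|(1-\Pi)\phi^{\kappa(k)}\|\lesssim e^{-L^\gamma/2}/\kappa_0$. Together with~\eqref{eq:phi}, this gives $\|\Pi\one_0\|\ge\frac12$. By~\eqref{eq:tail}, some $\psi\in\Bf(k)$, with eigenvalue $|k|^2+\kappa$ and $|\kappa|\le\kappa_0$, satisfies $|\psi(0)|\ge e^{-L^\sigma}$. Proposition~\ref{prop:loc} then gives $|\psi(\xi)|\le e^{-|\xi|^\sigma}$ for $|\xi|\ge L$.

The eigenvalue equation on $\Lambda'$ can be written as
\[(1-G^\kappa)(\one_{\Lambda_L}\psi)=\psi(0)\one_0+G^\kappa(\one_{|\xi|>L}\psi).\]
Lemma~\ref{lem:fv} thus yields $\|\psi-\psi(0)\phi^\kappa\|_{\ell^1}\le e^{-L^\sigma/2}$. Since $\|\psi\|=1$ and $\|\phi^\kappa\|\le\frac{11}{10}$, we get $|\psi(0)|^2>\frac12$. So $k\in\Gc$, $\psi=\psi_k$, and $\psi_k(0)>0$. In particular, $0\le1-\psi_k(0)\le\sum_{\xi\ne0}|\psi_k(\xi)|$. By~\eqref{eq:phi},
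\[|\psi_k(\xi)|\lesssim\lambda e^{-|\xi|^\gamma}|D_\xi|^{-1}+e^{-L^\sigma/2}\qquad\text{on }\Lambda'.\]
Combining these bounds with Lemma~\ref{lem:O}, we obtain
\begin{equation}\label{eq:close}
\sum_\xi\|\psi_k(\xi)-\one_0(\xi)\|_{\Ld^2(\Oc',\mf)}\lesssim\lambda^{1/2}.
\end{equation}

\step2 Conclusion.

Let $|\hat g|\le\langle k\rangle^{-q}$. On $\Oc'$ we use~\eqref{eq:S} and~\eqref{eq:close}, and on its complement we use the unitarity of $\Tc_\lambda$. This gives $\|\Tc_\lambda g-g\|\lesssim\lambda^{1/2}$. Since $|\hat U^t_\lambda|=|\hat u^\circ|$, this bound applies to $g=U_\lambda^t$, uniformly in $t$. By the normal form (i),
\[u^t_\lambda-U^t_\lambda=e^{-it\Lc_\lambda}(u^\circ-\Tc_\lambda u^\circ)+(\Tc_\lambda U_\lambda^t-U_\lambda^t),\]
and~\eqref{eq:main} follows.\qed

\end{document}
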